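\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Out}{\operatorname{Out}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolic actions of exotic lattices]{Hyperbolic actions of lattices on\\ exotic Euclidean buildings are degenerate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice on a thick irreducible Euclidean building of dimension at least two. We prove that no action of $\Gamma$ on a hyperbolic space has a loxodromic element, and that the second bounded cohomology of $\Gamma$ vanishes for all separable dual coefficients. The building need not come from an algebraic group. Thus the rigidity theorems of Haettel and of Burger--Monod hold for all exotic lattices of types $\tilde A_2$, $\tilde C_2$ and $\tilde G_2$.
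\end{abstract}

\maketitle

\section{Introduction}

Is higher rank geometry enough to prevent a group from acting on a hyperbolic space, or is an ambient algebraic group needed? Haettel \cite{Hae} proved that lattices in simple algebraic groups of rank at least two have only degenerate actions on hyperbolic spaces. Over a non-archimedean field, such a lattice acts on a Euclidean building. In dimension two there are also \emph{exotic} buildings, which have lattices but do not come from any algebraic group. In this paper we settle the problem for these lattices. We do so with the method of coarse metric ergodicity, which Bader, Caprace, Furman and Sisto \cite{BCFS} introduced for lattices in Lie groups.

\subsection{Generalities on lattices on buildings}

Throughout the paper, $X$ is a thick, locally finite, irreducible Euclidean building of dimension at least two, and $\Ch(X)$ is its set of chambers. A \emph{lattice on $X$} is a group $\Gamma$ acting on $X$ by automorphisms, with finite chamber stabilizers, such that
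\[
 \sum_{c\in\Gamma\backslash\Ch(X)}\frac1{|\Gamma_c|}<\infty .
\]
It is \emph{uniform} if the sum has finitely many terms. By Tits' classification, $X$ is a Bruhat--Tits building if $\dim X\ge3$. The exotic buildings are therefore of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. Their automorphism groups can be discrete, in which case there is no larger group to which an action of $\Gamma$ could usefully be induced.

An isometry of a hyperbolic space is \emph{loxodromic} if its stable translation length is positive. By Gromov's classification, an action without loxodromic elements has bounded orbits or a single limit point at infinity (see \cite[\S3]{CCMT}). Every countably infinite group has actions of both kinds, and we call them \emph{degenerate}.

\subsection{Hyperbolic rigidity}

Our main theorem says that a lattice on $X$ has no other actions.

\begin{theorem}\label{T:hyp}
Let $\Gamma$ be a lattice on a thick, locally finite, irreducible Euclidean building of dimension at least two. Then every isometric action of $\Gamma$ on a geodesic Gromov hyperbolic space is degenerate.
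\end{theorem}

The hyperbolic space need not be proper, and $\Gamma$ need not be uniform or undistorted. For lattices in simple algebraic groups over non-archimedean local fields we recover Haettel's theorem.

For exotic buildings, the earlier results that we know of concern special kinds of actions. Uniform lattices have property~(T), by Cartwright--M\l otkowski--Steger, Pansu and \.Zuk in type $\tilde A_2$ and by Oppenheim \cite{Opp} in general, so they have fixed points on trees. L\'ecureux, de la Salle and Witzel \cite{LSW} proved strong property~(T) for uniform $\tilde A_2$-lattices, which by Lafforgue \cite{Laf} gives bounded orbits on hyperbolic graphs of bounded degree. The normal subgroup theorem of Bader, Furman and L\'ecureux \cite{BFL} rules out non-elementary acylindrical actions of the same groups. None of these results applies to a general action, or even to an action on a quasi-line.

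\subsection{Bounded cohomology}

To exclude quasi-lines one has to control quasimorphisms. For lattices in algebraic groups this is done by the theorems of Burger and Monod \cite{BM1,BM2}. Our second theorem is their counterpart for buildings. A \emph{separable dual module} is a norm-separable Banach space which is the dual of a Banach space with a linear isometric $\Gamma$-action. Examples are $\bbR$ and all separable unitary representations.

\begin{theorem}\label{T:bc}
Let $\Gamma$ be as in Theorem~\ref{T:hyp}. Then $H^2_b(\Gamma,V)=0$ for every separable dual module $V$.
\end{theorem}

\begin{corollary}\label{C:list}
Let $\Gamma$ be as in Theorem~\ref{T:hyp}.
\begin{enumerate}
\item Every quasimorphism of $\Gamma$ is bounded, as is every quasi-cocycle with values in a unitary representation. Stable commutator length vanishes on $[\Gamma,\Gamma]$.
\item Every homomorphism from $\Gamma$ to the mapping class group of a finite type surface, or to $\Out(F_n)$, has finite image.
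\item Every action of $\Gamma$ on the circle by homeomorphisms has a finite orbit.
\end{enumerate}
\end{corollary}

For $\tilde A_2$-groups, circle actions were studied earlier by Bader, Furman and Shaker \cite{BFS}.

Bestvina and Fujiwara \cite{BF2} used bounded cohomology to recognize the higher rank locally symmetric spaces among non-positively curved manifolds of finite volume. Together with the rank rigidity theorem of Ballmann and Brin \cite{BB}, our results give a similar criterion for $2$-complexes.

\begin{corollary}\label{C:complex}
Let $Z$ be a two-dimensional piecewise Euclidean $\mathrm{CAT}(0)$ simplicial complex in which every edge lies in at least two triangles, and which is not isometric to a product of two trees. Let $\Gamma$ act on $Z$ properly and cocompactly by simplicial isometries. The following are equivalent: $Z$ is isometric to a thick Euclidean building; all actions of $\Gamma$ on hyperbolic spaces are degenerate; $H^2_b(\Gamma,\bbR)=0$.
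\end{corollary}

\begin{example}
Theorems~\ref{T:hyp} and~\ref{T:bc} apply to the uniform lattices on exotic $\tilde A_2$-buildings, which are not linear over any field by Bader--Caprace--L\'ecureux \cite{BCL}. They also apply to the exotic $\tilde C_2$-lattices of Essert \cite{Ess} and of Stamer--Titz Mite \cite{ST}.
\end{example}

\subsection{Outline of proofs}

The key idea of \cite{BCFS} is that boundary theory applies to non-proper hyperbolic spaces once ergodicity is strengthened to \emph{coarse metric ergodicity}. If $B$ is an amenable $\Gamma$-space and $B\times B$ has this property, then a sufficiently non-degenerate action on $Y$ gives exactly two equivariant maps $B\times B\to\partial Y$. Following Bader and Furman \cite{BaF}, one then lets the Weyl group permute these two maps. In \cite{BCFS} both the ergodicity of $B\times B$ and the final contradiction come from the ambient Lie group.

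In Section~\ref{S:erg} we replace that group by the space of parametrized apartments of $X$, with its uniform measure. For type $\tilde A_2$ this space, and the use of Hopf's argument on it, go back to \cite{BCL,BFL}. Our substitute for the root subgroups is Lemma~\ref{L:refl}: a function of a random apartment which can be read from either side of a wall is invariant under the reflection in that wall. We prove coarse metric ergodicity for pairs of chambers at infinity. Using the reflection lemma, we also prove metric ergodicity for every non-trivial translation, including the singular ones.

In Section~\ref{S:van} we deduce Theorem~\ref{T:bc} from the ergodicity of singular translations. We also give a short proof of property~(T) that covers non-uniform lattices. In Section~\ref{S:hyp} these two results dispose of actions with a finite orbit at infinity, and a second use of the reflection lemma completes the Weyl group argument.

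\section{Coarse metric ergodicity for buildings}\label{S:erg}

\subsection{Definitions}

Let $\Gamma$ be a lattice on $X$. It is countable, and its finite index subgroups are lattices on $X$. The conclusions of Theorems~\ref{T:hyp} and~\ref{T:bc}, and property~(T), pass to finite index overgroups. We may therefore assume in their proofs that $\Gamma$ preserves types. Define $\theta(c)=1/|\Gamma_c|$ on a set of orbit representatives in $\Ch(X)$, and $\theta=0$ elsewhere. Then
\begin{equation}\label{E:theta}
 \sum_{\gamma\in\Gamma}\theta(\gamma c)=1\ \text{ for every }c,\qquad\sum_{c}\theta(c)<\infty .
\end{equation}

Let $\Omega$ be a Lebesgue space with a measure class preserving $\Gamma$-action. By a \emph{$\Gamma$-map} we mean a measurable equivariant map, considered up to null sets. The space $\Omega$ is \emph{metrically ergodic} if every $\Gamma$-map from $\Omega$ to a separable metric space with an isometric $\Gamma$-action is constant. This implies ergodicity. Following \cite[\S2.1]{BCFS}, $\Omega$ is \emph{coarsely metrically ergodic} if every Borel metric on a conull subset of $\Omega$, which is $\Gamma$-invariant almost everywhere on $\Omega\times\Omega$, is essentially bounded.

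We refer to \cite{AB} for buildings, and we use the complete system of apartments. Let $(W,S)$ be the affine Coxeter system of $X$, with length function $\ell$, Coxeter complex $\Sigma$ and base chamber $c_0$. For $s\in S$, let $H_s$ be the half-apartment of $\Sigma$ that contains $c_0$ but not $sc_0$. Write $W=\Lambda\rtimes W_0$, where $\Lambda$ is the group of translations and $W_0$ is the stabilizer of a special vertex of $c_0$. The group $W_0$ is an irreducible finite Coxeter group, generated by $S_0=S\setminus\{s_0\}$ for some $s_0\in S$.

The sector at that vertex which contains $c_0$ defines a chamber at infinity $\sigma_+$ of $\Sigma$. Its opposite is denoted by $\sigma_-$. A translation is \emph{dominant} if it is trivial or points to the closure of $\sigma_+$. The function $\ell$ is additive on dominant translations.

Since $X$ is thick and its rank two residues are spherical, the number of chambers on a panel of type $s$ depends only on $s$ \cite{Par}. We denote it by $q_s+1$, so that $q_s\ge2$. Adjacent chambers are understood to be distinct. A set of chambers of $\Sigma$ is \emph{convex} if it is non-empty and closed under minimal galleries, or equivalently if it is a non-empty intersection of half-apartments. Finite sets have finite convex hulls. We use the following standard facts.
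\begin{itemize}
\item[(B1)] A map from a set of chambers of $\Sigma$ to $\Ch(X)$ that preserves Weyl distances extends to a type-preserving isomorphism of $\Sigma$ onto an apartment. The extension is unique on the convex hull of the set.
\item[(B2)] If two apartments intersect in a half-apartment, then the two complementary half-apartments form an apartment.
\end{itemize}

\subsection{Random apartments}

Let $\cF$ be the set of type-preserving isomorphisms $F$ from $\Sigma$ onto an apartment of $X$. The group $\Gamma$ acts on $\cF$ on the left, and $W$ acts on the right by $Fw=F\circ w$. The space $\cF$ is the disjoint union of the profinite sets $\cF_c=\{F: F(c_0)=c\}$.

\begin{lemma}\label{L:measure}
There is a Borel measure $\mu$ on $\cF$, invariant under $\Gamma$ and $W$, whose restriction $\mu_c$ to each $\cF_c$ is a probability measure, and which has the following property.
\begin{itemize}
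\item[(M)] Let $E$ be convex, and let $a\in E$ and $b\notin E$ be $s$-adjacent. Conditionally on $F|_E$, the chamber $F(b)$ is uniformly distributed among the $q_s$ chambers that are $s$-adjacent to $F(a)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E,a,b$ be as in (M). By convexity, $E$ lies on the same side as $a$ of the wall between $a$ and $b$. Hence each of the $q_s$ choices for the image of $b$ extends $F|_E$ to a map on $E\cup\{b\}$ that preserves Weyl distances. By (B1), $F|_E$ has exactly $q_s$ extensions to the convex hull of $E\cup\{b\}$.

By induction, for finite convex sets $E\subset E'$ the number $N(E,E')$ of extensions of $F|_E$ to $E'$ does not depend on $F$. These numbers are $W$-invariant and multiplicative in chains. If $a,b\in E$ are $s$-adjacent, then
\[
 N(\{a\},E)=q_sN(\{a,b\},E)=N(\{b\},E).
\]
So $N(E)=N(\{a\},E)$ does not depend on $a\in E$. Give mass $1/N(E)$ to each non-empty fibre of the map $F\mapsto F|_E$. These masses are consistent, and they define an invariant measure with $\mu(\cF_c)=1$. Property (M) holds for finite $E$ by construction, and follows for all $E$ by exhaustion.
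\end{proof}

Although $\mu$ is infinite, we use probabilistic language for it. Conditioning on the image of any one chamber gives a probability measure.

\subsection{The reflection lemma}

The next lemma plays the role of the fact that, in an algebraic group, two opposite root groups generate a representative of the corresponding reflection.

\begin{lemma}\label{L:refl}
Let $r\in W$ be a reflection, and let $H^+$, $H^-$ be the two sides of its wall. Let $f$ be a measurable map from $\cF$ to a standard Borel space. Assume that $f$ agrees almost everywhere with a function of $F|_{H^+}$, and also with a function of $F|_{H^-}$. Then $f(Fr)=f(F)$ for almost every $F$.
\end{lemma}

\begin{proof}
Choose $s$-adjacent chambers $a\in H^+$ and $b=ra\in H^-$. For $F\in\cF$ and a chamber $e$ which is $s$-adjacent to $F(a)$, set
\[
 R(F,e)=\{\Phi\colon H^-\to X\ :\ \Phi(b)=e,\ F|_{H^+}\cup\Phi\in\cF\}.
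\]
The walls parallel to that of $r$ cut $H^-$ into consecutive strips. Give $R(F,e)$ the probability measure obtained by choosing the restrictions of $\Phi$ to these strips one after the other, each time uniformly among the possible ones. This measure depends only on the set $R(F,e)$. The convex hull of a half-apartment and an adjacent chamber is the next half-apartment. So by (M) and (B1), our measure is the conditional law of $F|_{H^-}$ given $F|_{H^+}$ and $F(b)=e$.

Suppose that $e\neq F(b)$ and $\Phi\in R(F,e)$. The images of $F$ and of $F|_{H^+}\cup\Phi$ intersect exactly in $F(H^+)$, so (B2) gives $\Phi\in R(Fr,e)$. By symmetry, $R(F,e)=R(Fr,e)$.

Now choose $F$ according to $\mu$, then $e$ uniformly among the $q_s-1\ge1$ chambers of the panel other than $F(a)$ and $F(b)$, and then $\Phi\in R(F,e)$ at random. Put
\[
 F'=F|_{H^+}\cup\Phi,\qquad F''=(Fr)|_{H^+}\cup\Phi .
\]
Given $F|_{H^+}$, the chamber $e$ is uniform among all $q_s$ neighbours of $F(a)$. Hence $F'$ has law $\mu$. Since $F''$ is obtained from $Fr$ by the same procedure, it too has law $\mu$. In the sequence $F,F',F'',Fr$, any two consecutive terms agree on $H^+$ or on $H^-$. Thus $f$ almost surely takes the same value on all four.
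\end{proof}

\subsection{Chambers at infinity}

Let $B$ be the space of chambers at infinity of $X$. For $c\in\Ch(X)$ and $\eta\in B$ there are $F\in\cF_c$ and a chamber at infinity $\tau$ of $\Sigma$ with $F(\tau)=\eta$. The chamber $\tau$ does not depend on $F$, and we denote it by $\delta(c,\eta)$. Projecting to a panel a sequence of chambers that tends to an interior point of $\eta$ gives the following.
\begin{itemize}
\item[(B3)] On each panel of type $s$ there is exactly one chamber $c$ for which $\delta(c,\eta)$ lies in the boundary at infinity of $H_s$. All other chambers $c'$ of the panel satisfy $\delta(c',\eta)=s\,\delta(c,\eta)$.
\end{itemize}
Let $B_c^\sigma=\{\eta:\delta(c,\eta)=\sigma\}$. Let $\nu_c^\sigma$ be the law of $F(\sigma)$ under $\mu_c$, which is a probability measure on $B_c^\sigma$, and let $\nu_c$ be the average of the measures $\nu_c^\sigma$ over all $\sigma$. We abbreviate the superscripts $\sigma_\pm$ to $\pm$.

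Fix a translation $t_+\in\Lambda$ pointing to the interior of $\sigma_+$. The chambers $t_+^nc_0$, $n\in\bbZ$, lie on a minimal gallery $(a_i)_{i\in\bbZ}$ with $a_0=c_0$. Let $E_+$ be the convex hull of $\{a_i:i\ge0\}$.

\begin{lemma}\label{L:boundary}
\begin{enumerate}
\item All the measures $\nu_c$ belong to one $\Gamma$-invariant measure class $\nu$.
\item The chamber $F(\sigma_+)$ is a function of $F|_{E_+}$. Under $\mu_c$, the chamber $F(\sigma_-)$ is independent of $F|_{E_+}$.
\item For all $\eta,\eta'\in B$ and $\nu$-almost every $\xi$, there is a chamber $c$ with $\xi\in B_c^+$ and $\eta,\eta'\in B_c^-$.
\item The map $F\mapsto(F(\sigma_+),F(\sigma_-))$ identifies $\cF/\Lambda$ with $(B\times B,\nu\times\nu)$ as a Lebesgue $\Gamma$-space.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\tau$ lie in the boundary at infinity of $H_s$. By (M), the chambers $F(\tau)$ and $F(sc_0)$ are independent under each $\mu_{c'}$. Since $\mu$ is invariant under $s$, it follows that $\nu_c^{s\tau}$ is the average of $\nu_{c'}^\tau$ over the chambers $c'$ that are $s$-adjacent to $c$. So the class of $\nu_c^\tau+\nu_c^{s\tau}$ depends only on the $s$-panel of $c$. Summing over $\tau$, we see that adjacent chambers give equivalent measures.

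(2) The chamber $F(\sigma_+)$ is determined by $(F(a_i))_{i\ge0}$, and $F(\sigma_-)$ by $(F(a_i))_{i\le0}$. The convex hull of $\{a_j:j\ge i\}$ does not contain $a_{i-1}$. Apply (M) to these hulls for $i=0,-1,-2,\dots$.

(3) Write $a_i=w_ic_0$ with $w_i\in W$, and set $\tau_i=w_i\,\delta(F(a_i),\eta)$. Let $r_i$ be the reflection exchanging $a_i$ and $a_{i+1}$. Note that $\sigma_+$ is on the side of $a_{i+1}$. If $\tau_i$ is on the side of $a_i$, then $\tau_{i+1}=\tau_i$ by (B3). Otherwise (B3) and (M) show that, conditionally on $(F(a_j))_{j\le i}$, we have $\tau_{i+1}=\tau_i$ with probability $1/q_s\le1/2$, and $\tau_{i+1}=r_i\tau_i$ with the remaining probability. In the latter case the gallery distance from $\sigma_+$ increases strictly.

Hence $(\tau_i)$ is eventually constant. For any $\tau\ne\sigma_-$, the gallery $(a_i)_{i\geq 0}$ crosses infinitely many walls that have $\tau$ and $\sigma_+$ on the same side. So almost surely the eventual value is $\sigma_-$. The same applies to $\eta'$. For $\xi=F(\sigma_+)$ we can therefore take $c=F(t_+^nc_0)$ with $n$ large.

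(4) By (2), the image of $\mu_c$ is $\nu_c^+\times\nu_c^-$. By (1), this is equivalent to the restriction of $\nu\times\nu$ to $B_c^+\times B_c^-$. By (3), these sets cover almost all of $B\times B$. Two opposite chambers at infinity lie in a unique apartment, so the non-empty fibres of the map are the $\Lambda$-orbits.
\end{proof}

\subsection{Averaging over cones}\label{SS:cones}

A \emph{cone} in $\Sigma$ is a set of one of three kinds: a vertex, a sector whose tip is a vertex, or a \emph{sector panel}, by which we mean a codimension one face of such a sector that is contained in a wall. There are countably many cones in $\Sigma$. A cone in $X$ is the image of one of them under some $F\in\cF$.

By barycentric coordinates, every point of $X$ is a probability measure on the vertex set $X^0$. For a cone $Q\subset X$, let $m^n_Q\in\Prob(X^0)$ be the average of the points of $Q$ within distance $n$ of its tip, for the Lebesgue measure of $Q$. Then $m^n_{\gamma Q}=\gamma m^n_Q$. If $Q'\subset Q$ is a \emph{subcone}, that is, a cone which is a translate of $Q$, a comparison of volumes gives
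\begin{equation}\label{E:folner}
 \|m^n_Q-m^n_{Q'}\|_1\longrightarrow0 .
\end{equation}
Recall that any two sectors with the same chamber at infinity have a common subcone. We fix a vertex of $X$, and write $Q(\xi)$ for the sector from this vertex to $\xi\in B$.

\subsection{Ergodicity}

We come to the main result of this section.

\begin{theorem}\label{T:erg}
\begin{enumerate}
\item The $\Gamma$-space $(B,\nu)$ is amenable.
\item The $\Gamma$-space $B\times B$ is metrically ergodic and coarsely metrically ergodic.
\item Let $1\neq t\in\Lambda$. Let $f$ be a $\Gamma$-map from $\cF$ to a separable metric space with an isometric $\Gamma$-action. If $f(Ft)=f(F)$ almost everywhere, then $f$ is constant.
\end{enumerate}
\end{theorem}

The proof uses a coarse form of Hopf's argument. We call a pseudo-metric \emph{$D$-separable} if its domain is a countable union of Borel sets of diameter at most $D$. For a convex set $E$, let $\mu\times_E\mu$ be the law of a pair $(F,F')$ whose members have law $\mu$, agree on $E$, and are conditionally independent given $F|_E$. This measure is $\Gamma$-invariant.

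\begin{lemma}\label{L:hopf}
Let $E$ be convex and $t\in\Lambda$. Assume that every finite set of chambers $K$ satisfies $t^nK\subset E$ for all large $n$. Let $\rho$ be a $D$-separable Borel pseudo-metric on a conull subset of $\cF$, such that $\Gamma$ and $t$ preserve this subset and act on it isometrically. Then $\rho(F,F')\le D$ for $(\mu\times_E\mu)$-almost every pair.
\end{lemma}

\begin{proof}
Write $\lambda=\mu\times_E\mu$ and $Z=\{(F,F'):\rho(F,F')>D\}$. Put $h_n(F,F')=\theta(F(t^nc_0))$. By \eqref{E:theta} and the $\Gamma$-invariance of $\lambda$ and $Z$,
\[
 \int_Zh_0\,d\lambda=\sum_\gamma\int_Zh_0\cdot(h_n\circ\gamma)\,d\lambda=\int_Zh_n\,d\lambda=\sum_c\theta(c)\,p_n(c),
\]
where
\[
 p_n(c)=\lambda\{(F,F'): Ft^n\in\cF_c,\ \rho(Ft^n,F't^n)>D\}\le1 .
\]
Let $\kappa$ be an integer-valued Borel function whose fibres have diameter at most $D$. Fix $c$ and $\epsilon>0$. There is a finite set $K\ni c_0$ such that $\kappa$ agrees with a function of $F|_K$ outside a set of $\mu_c$-measure $\epsilon$. For large $n$ the maps $Ft^n$ and $F't^n$ agree on $K$, and on the event $Ft^n\in\cF_c$ they both have law $\mu_c$. Hence $p_n(c)\le2\epsilon$.

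By dominated convergence, $\int_Zh_0\,d\lambda=0$. Summing over the $\Gamma$-translates of $h_0$ gives $\lambda(Z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:erg}]
(1) By \eqref{E:folner}, the Borel maps $\xi\mapsto m^n_{Q(\xi)}$ are asymptotically equivariant. Vertex stabilizers are finite, so there is an equivariant map $X^0\to\Prob(\Gamma)$. We obtain asymptotically equivariant maps $B\to\Prob(\Gamma)$, which is Reiter's condition for amenability. (See \cite{Lec} for a more general result.)

(2) We first prove the following estimate.
\begin{itemize}
\item[($*$)] A $\Gamma$-invariant $D$-separable Borel pseudo-metric $\rho$ on an invariant conull subset of $B\times B$ is at most $2D$ almost everywhere.
\end{itemize}
Pull $\rho$ back to $\cF$. Every half-apartment containing $E_+$ contains $c_0$ and has $\sigma_+$ at infinity, so Lemma~\ref{L:hopf} applies to $E_+$ and $t_+$. By Lemma~\ref{L:boundary}(2), on the event $F\in\cF_c$ the triple $(F(\sigma_+),F(\sigma_-),F'(\sigma_-))$ has law $\nu_c^+\times\nu_c^-\times\nu_c^-$. By Lemma~\ref{L:boundary}(3) we conclude that
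\[
 \rho\big((\xi,\eta),(\xi,\eta')\big)\le D\quad\text{for almost every }(\xi,\eta,\eta')\in B^3 .
\]
The same holds with the two factors exchanged, and ($*$) follows from the triangle inequality.

The pull-back of a separable metric under a $\Gamma$-map is $D$-separable for every $D>0$. So ($*$) gives metric ergodicity, and in particular ergodicity.

Now let $\rho$ be a Borel metric on a conull subset of $B\times B$ which is invariant almost everywhere. Set
\[
 \rho'(x,y)=\esssup_z|\rho(x,z)-\rho(y,z)|,\qquad \alpha(x)=\essinf_z\rho(x,z).
\]
By Fubini's theorem, on an invariant conull set $\rho'$ is an everywhere invariant Borel pseudo-metric and $\alpha$ is an invariant function. By ergodicity $\alpha$ is constant almost everywhere, and the triangle inequality gives $\rho'\le\rho\le\rho'+2\alpha$. Some $\rho'$-ball has positive measure, and its translates cover a conull set. On this set $\rho'$ is $D$-separable for some $D$. By ($*$), $\rho'$ and hence $\rho$ are essentially bounded.

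(3) We may assume that the target is complete. Let $U$ be the group of all $w\in W$ such that $f(Fw)=f(F)$ almost everywhere. Suppose that $U$ contains a translation $u$ which is not parallel to a given wall, with sides $H^\pm$. Then Lemma~\ref{L:hopf} applies to each of $H^+$ and $H^-$, with one of $u^{\pm1}$, with the pseudo-metric pulled back by $f$, and with every $D>0$. It shows that $f$ is almost everywhere a function of $F|_{H^+}$, and also of $F|_{H^-}$. By Lemma~\ref{L:refl}, the reflection in the wall lies in $U$. The same is true for all parallel walls, so $U$ also contains a non-trivial translation orthogonal to the wall.

Consider the set of parallel classes of walls all of whose reflections lie in $U$. It is non-empty because $t\in U$. We have just seen that, with any class, it contains all classes not orthogonal to it. By irreducibility it contains all classes, so $U=W$. Thus $f$ descends to $\cF/\Lambda=B\times B$, and is constant by (2).
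\end{proof}

\section{Vanishing theorems}\label{S:van}

In this section we prove Theorem~\ref{T:bc}, and then property~(T).

\subsection{Extending a cocycle to infinity}

Let $V$ be a separable dual module. Since $\Gamma$ acts on $X^0$ with finite stabilizers, $H^\bullet_b(\Gamma,V)$ is the cohomology of the complex of bounded, alternating, equivariant maps $(X^0)^{\bullet+1}\to V$; see \cite{BM2}. We fix a cocycle $\omega\colon(X^0)^3\to V$ in this complex.

We will have to evaluate $\omega$ on configurations at infinity that are not in general position, so we need an extension that is defined everywhere.

\begin{lemma}\label{L:extend}
The cocycle $\omega$ extends to a bounded, alternating, equivariant cocycle on triples of cones in $X$, with the following properties.
\begin{enumerate}
\item Its value does not change when a cone is replaced by a subcone. In particular, a sector may be replaced by its chamber at infinity.
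\item It is measurable on $(X^0\sqcup B)^3$. For all cones $Q_0,Q_1,Q_2$ in $\Sigma$, the map $F\mapsto\omega(F(Q_0),F(Q_1),F(Q_2))$ is $\mu$-measurable.
\end{enumerate}
\end{lemma}

\begin{proof}
For cones $Q_0,Q_1,Q_2$ in $X$, let $\omega_n(Q_0,Q_1,Q_2)$ be the integral of $\omega$ against $m^n_{Q_0}\times m^n_{Q_1}\times m^n_{Q_2}$. Each $\omega_n$ is an alternating equivariant cocycle extending $\omega$. Its values lie in the closed ball of radius $\|\omega\|_\infty$ in $V$. With the weak* topology, this ball is affinely homeomorphic to a compact convex subset of $\ell^2$.

Let $\Omega$ be the disjoint union of $(X^0\sqcup B)^3$ and of one copy of $\cF$ for each triple of cones in $\Sigma$, with a probability measure in the natural class. Representing $\xi\in B$ by $Q(\xi)$, we may regard $(\omega_n)$ as a bounded sequence in $L^2(\Omega,\ell^2)$. By weak compactness and Mazur's lemma, there are finite convex combinations $\omega_n'$ of $\{\omega_k:k\ge n\}$ that converge almost everywhere on $\Omega$.

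On every triple of cones, define the extension to be the weak* limit of $\omega'_n$ along a fixed non-principal ultrafilter. The algebraic identities pass to the limit, and (1) follows from \eqref{E:folner}. The limit is weak* measurable on $\Omega$, hence measurable because $V$ is separable.
\end{proof}

\subsection{Proof of Theorem~\ref{T:bc}}

We show in three steps that the extension vanishes almost everywhere on $B^3$.

\begin{claim}\label{C:flat}
Let $Q$ be a sector or a sector panel in $\Sigma$, and let $\sigma,\sigma'$ be chambers at infinity of $\Sigma$. Then $\omega(F(Q),F(\sigma),F(\sigma'))$ is almost everywhere equal to a constant $k(Q,\sigma,\sigma')$. If $\sigma,\sigma'$ are adjacent and $Q$ is a sector panel pointing to their common panel, then $k(Q,\sigma,\sigma')=0$.
\end{claim}

\begin{proof}
Since $\dim X\ge2$, there is $1\ne t\in\Lambda$ with $tQ\subset Q$. By Lemma~\ref{L:extend}, the function in question is a $t$-invariant $\Gamma$-map $\cF\to V$. It is constant by Theorem~\ref{T:erg}(3). In the special case, the reflection in the wall containing $Q$ fixes $Q$, exchanges $\sigma$ and $\sigma'$, and preserves $\mu$. As $\omega$ is alternating, the constant equals its own negative.
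\end{proof}

Call an apartment \emph{good} if the countably many identities of Claim~\ref{C:flat} hold for all its parametrizations $F\in\cF$. The image of almost every $F$ is good.

\begin{claim}\label{C:adjacent}
If $\sigma,\sigma'$ are adjacent, then $\omega(F(\sigma),F(\sigma'),\zeta)=0$ for almost every $(F,\zeta)\in\cF\times B$.
\end{claim}

\begin{proof}
Put $A=F(\Sigma)$, $\xi=F(\sigma)$ and $\xi'=F(\sigma')$, and let $v$ be the common panel of $\xi$ and $\xi'$. The laws of $(\xi,\zeta)$ and $(\xi',\zeta)$ are in the class $\nu\times\nu$. By Lemma~\ref{L:boundary}(4) we may thus assume that both pairs are opposite, that the apartments $A_1$ and $A_2$ which they span are good, and that $A$ is good.

We look for a sector panel pointing to $v$ in $A\cap A_1\cap A_2$. The chamber $\zeta$ has a panel opposite to $v$, so the convex hull of $\zeta$ and $v$ is a half-apartment at infinity. It lies in the boundaries of both $A_1$ and $A_2$. Hence $A_1\cap A_2$ is a half-apartment, whose wall $L$ has $v$ at infinity. By (B2) there is an apartment $A_3\supset L$ in which $\xi$ and $\xi'$ lie on opposite sides of $L$. The convex subcomplex $A\cap A_3$ contains sectors pointing to $\xi$ and to $\xi'$. It therefore contains a vertex of $L$, and with it the sector panel $R\subset L$ from this vertex to $v$. Thus $R\subset A\cap A_1\cap A_2$.

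The cocycle identity gives
\[
 \omega(\xi,\xi',\zeta)=\omega(R,\xi',\zeta)-\omega(R,\xi,\zeta)+\omega(R,\xi,\xi').
\]
The last term is zero because $A$ is good. Choose a parametrization $F_1$ of $A_1$ with $F_1(\sigma_+)=\xi$ and $F_1(\sigma_-)=\zeta$. Let $F_2$ be its composition with the isomorphism $A_1\to A_2$ that fixes $A_1\cap A_2$. Then $F_2(\sigma_-)=\zeta$, $F_2(\sigma_+)=\xi'$, and $R=F_1(Q)=F_2(Q)$ for a sector panel $Q$ in $\Sigma$. So both $\omega(R,\xi',\zeta)$ and $\omega(R,\xi,\zeta)$ equal $k(Q,\sigma_+,\sigma_-)$, and they cancel.
\end{proof}

\begin{claim}\label{C:zero}
The cocycle $\omega$ vanishes almost everywhere on $B^3$.
\end{claim}

\begin{proof}
Take a gallery $\sigma_+=\sigma_0,\sigma_1,\dots,\sigma_N=\sigma_-$ and put $\xi_i=F(\sigma_i)$. Then
\[
 \omega(\xi_0,\xi_N,\zeta)=\sum_{i=0}^{N-1}\big(\omega(\xi_i,\xi_{i+1},\zeta)-\omega(\xi_0,\xi_i,\xi_{i+1})\big).
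\]
By Claims~\ref{C:flat} and~\ref{C:adjacent}, the right-hand side is constant almost everywhere on $\cF\times B$. By Lemma~\ref{L:boundary}(4), $\omega$ is constant almost everywhere on $B^3$. Being alternating, it is zero.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{T:bc}]
For $x\in X^0$, let $\nu_x$ be the average of $\nu_c$ over the chambers containing $x$. Define
\[
 b(x,y)=\int\!\!\int\big(\omega(x,y,\eta)-\omega(x,\xi,\eta)\big)\,d\nu_x(\xi)\,d\nu_y(\eta).
\]
This map is bounded and equivariant. Integrate the cocycle identities for $(x,y,z,\zeta)$, $(x,y,\eta,\zeta)$ and $(x,\xi,\eta,\zeta)$ against $\nu_x\times\nu_y\times\nu_z$. Their alternating sum reads
\[
 b(y,z)-b(x,z)+b(x,y)=\omega(x,y,z)-\int_{B^3}\omega\,d(\nu_x\times\nu_y\times\nu_z).
\]
The last integral is zero by Claim~\ref{C:zero}. So $\omega$ is the coboundary of $b$, and hence of the alternating part of $b$.
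\end{proof}

\subsection{Property (T)}

We also need to know that $\Gamma$ has no non-zero homomorphism to $\bbR$. For uniform lattices the following proposition is due to Oppenheim \cite{Opp}. As in that paper and in \cite{Laf}, we show that a sequence of averaging operators converges in norm.

\begin{prop}\label{P:T}
Every lattice on $X$ has property~$(T)$.
\end{prop}

\begin{proof}
Let $(\pi,\mathcal H)$ be a unitary representation of $\Gamma$. Consider the Hilbert space of equivariant maps $u\colon\Ch(X)\to\mathcal H$ with $\|u\|^2=\sum_c\theta(c)\|u(c)\|^2<\infty$. Averaging over panels of type $s$ is an orthogonal projection of this space, which we write as $1-P_s$. Averaging over the $s$-adjacent chambers is then the contraction $M_s=(1-P_s)-q_s^{-1}P_s$, and
\begin{equation}\label{E:drop}
 \|M_su\|^2=\|u\|^2-(1-q_s^{-2})\|P_su\|^2 .
\end{equation}
For a reduced word $w=s_1\cdots s_j$, the operator $M_w=M_{s_1}\cdots M_{s_j}$ averages over the chambers at Weyl distance $w$, so it depends only on $w$. In particular $M_{tt'}=M_tM_{t'}$ for dominant translations $t,t'$.

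Let $s\in S_0$. Since $\dim X\ge2$, there is a dominant translation $t_s\ne1$ parallel to the wall of $s$. We have $st_s=t_ss$ and $\ell(st_s)=\ell(t_s)+1$, so $M_{t_s}$ commutes with $P_s$. We claim that $\|M_{t_s}P_s\|<1$. Otherwise there are unit vectors $u_j=P_su_j$ with $\|M_{t_s}u_j\|\to1$. Reading a reduced word for $t_s$ from right to left and using \eqref{E:drop}, we find that $\|P_{s'}u_j\|\to0$ for each of its letters $s'$. But $s$ is one of these letters, because $S\setminus\{s\}$ generates a finite group. This is a contradiction.

Choose $\lambda\in(0,1)$ with $\|M_{t_s}P_s\|\le\lambda$ for all $s\in S_0$. Put $t=\prod_{s\in S_0}t_s$ and $T_n=M_t^n$. For every dominant $t'$, the operator $M_{t'}T_n$ is $M_{t_s}^n$ times a contraction. Therefore
\begin{equation}\label{E:decay}
 \|P_sM_{t'}T_n\|\le\lambda^n\qquad(s\in S_0).
\end{equation}

It remains to deal with $s_0$. Write $\approx$ for equality up to an operator of norm $O(\lambda^n)$. Taking $t'=1$ in \eqref{E:decay} gives $M_wT_n\approx T_n$ for $w\in W_0$. Let $r\in W_0$ be the reflection whose wall is parallel to that of $s_0$. Then $t'=s_0r$ is the translation by the coroot of the highest root. It is dominant and has length $1+\ell(r)$. So $M_{t'}T_n\approx M_{s_0}T_n$, and \eqref{E:decay} gives $P_sM_{s_0}T_n\approx0$ for $s\in S_0$. Every power of $M_{s_0}$ is a linear combination of $1$ and $M_{s_0}$. Hence $M_sM_{s_0}^jT_n\approx M_{s_0}^jT_n$ for all $j\geq 0$ and $s\in S_0$. If $s_0$ occurs $k$ times in a reduced word for $t$, then $k\ge1$ and
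\[
 T_{n+1}=M_tT_n\approx M_{s_0}^kT_n .
\]
It follows that
\[
 \|P_{s_0}T_{n+1}\|\le\tfrac12\|P_{s_0}T_n\|+O(\lambda^n),\qquad
 \|T_{n+1}-T_n\|\le2\|P_{s_0}T_n\|+O(\lambda^n).
\]
So both left-hand sides decay exponentially, and $T_n$ converges in norm to an operator $T$ with $P_sT=0$ for all $s\in S$. The maps in the range of $T$ are constant, and their values are invariant vectors.

Suppose that $(v_j)$ is a sequence of almost invariant unit vectors in $\mathcal H$. The maps $u_j(c)=\sum_\gamma\theta(\gamma^{-1}c)\pi(\gamma)v_j$ are equivariant and bounded by $1$, and $\|u_j(c)-v_j\|\to0$ for each $c$. By dominated convergence, $\|u_j\|^2\to\sum_c\theta(c)>0$ and $\|P_su_j\|\to0$ for all $s$. Thus $\|T_n\|=1$ for every $n$. So $T\ne0$, and $\pi$ has a non-zero invariant vector.
\end{proof}

\section{Actions on hyperbolic spaces}\label{S:hyp}

We now prove Theorem~\ref{T:hyp}. Assume, for a contradiction, that $\Gamma$ acts on a geodesic hyperbolic space $Y$ with a loxodromic element.

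We may assume that $Y$ is separable. Indeed, start from an orbit, add a countable dense subset of a geodesic between each pair of its points, take all $\Gamma$-translates, and repeat. The union of the resulting sets is countable and invariant. Joining its points at distance at most $2$ gives a countable graph that is equivariantly quasi-isometrically embedded in $Y$, and we replace $Y$ by this graph.

\subsection{Excluding a fixed point or pair at infinity}

Suppose that $\Gamma$ preserves a point or a pair of points of $\partial Y$. Then a subgroup $\Gamma'$ of index at most $2$ fixes a point. The associated Busemann quasimorphism of $\Gamma'$ is homogeneous and does not vanish on loxodromic elements \cite[Proposition~3.7 and Lemma~3.8]{CCMT}. By Theorem~\ref{T:bc} it is a homomorphism, and by Proposition~\ref{P:T} it is zero. This is impossible, since $\Gamma'$ contains a loxodromic element.

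\subsection{The boundary map}

We can now use the following result, which is the case $B_-=B_+$ of \cite[Theorem~3.1]{BCFS}.

\begin{theorem}[Bader--Caprace--Furman--Sisto]\label{T:BCFS}
Let $\Gamma$ be a countable group and $B$ an amenable Lebesgue $\Gamma$-space such that $B\times B$ is ergodic and coarsely metrically ergodic. Suppose that $\Gamma$ acts isometrically on a separable geodesic hyperbolic space $Y$, with unbounded orbits and with no invariant point or pair of points in $\partial Y$. Then there is a $\Gamma$-map $\phi\colon B\to\partial Y$ with $\phi(\xi)\ne\phi(\eta)$ for almost every $(\xi,\eta)$. The only $\Gamma$-maps $B\times B\to\partial Y$ are $(\xi,\eta)\mapsto\phi(\xi)$ and $(\xi,\eta)\mapsto\phi(\eta)$.
\end{theorem}

By Theorem~\ref{T:erg}, this applies to the space of chambers at infinity. By Lemma~\ref{L:boundary}(4), there are exactly two $\Lambda$-invariant $\Gamma$-maps $\cF\to\partial Y$, namely
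\[
 f_+(F)=\phi(F(\sigma_+))\qquad\text{and}\qquad f_-(F)=\phi(F(\sigma_-)).
\]
The group $W_0$ preserves $\mu$, normalizes $\Lambda$ and commutes with $\Gamma$. It therefore permutes $f_+$ and $f_-$, and its longest element exchanges them. So the stabilizer $U$ of $f_+$ has index $2$ in $W_0$.

\begin{claim}\label{C:weyl}
Let $w\in U$ and $s\in S_0$. If $\ell(sw)<\ell(w)$, then $s\in U$.
\end{claim}

\begin{proof}
The wall of $s$ separates $\sigma_+$ from $w\sigma_+$. By definition, $f_+$ depends only on the restriction of $F$ to the side of $\sigma_+$. Since $w\in U$, it agrees almost everywhere with $\phi(F(w\sigma_+))$, which depends only on the restriction of $F$ to the other side. Now apply Lemma~\ref{L:refl}.
\end{proof}

\subsection{Conclusion}

Since $U\ne W_0$, some $s\in S_0$ is not in $U$. As $W_0$ is irreducible of rank at least two, some $s'\in S_0$ does not commute with $s$. The words $ss'$ and $ss's$ are both reduced. One of them lies in $U$, because $U$ has index $2$ and $s\notin U$. Claim~\ref{C:weyl} gives $s\in U$. This contradiction proves Theorem~\ref{T:hyp}.\qed

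\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{C:list}]
(1) A quasi-cocycle takes its values in a separable subrepresentation. By Theorem~\ref{T:bc} it is at bounded distance from a cocycle, which is bounded by Proposition~\ref{P:T}. Quasimorphisms are a special case, and the last assertion follows from Bavard duality \cite{Bav}.

(2) Let $\Delta$ be the image. It has property~(T), so it is finitely generated. A surjection of groups induces an injection in second bounded cohomology \cite{Bou}, so $H^2_b(\Delta,\bbR)=0$. A finitely generated subgroup of a mapping class group \cite{BF1} or of $\Out(F_n)$ \cite{HM} is either virtually abelian or has infinite-dimensional second bounded cohomology. Thus $\Delta$ is virtually abelian, and by property~(T) it is finite.

(3) We may assume that the action preserves orientation. Its real bounded Euler class vanishes by Theorem~\ref{T:bc}, so it preserves a probability measure; see \cite{Ghy,BM1}. The rotation number is then a homomorphism whose kernel fixes the support of this measure pointwise. By Proposition~\ref{P:T}, the kernel has finite index.
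\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:complex}]
By \cite{BB}, either $Z$ is isometric to a thick building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$, or $\Gamma$ contains a rank one isometry and is not virtually cyclic. In the first case Theorems~\ref{T:hyp} and~\ref{T:bc} show that all three conditions hold. In the second case $Z$ is not a Euclidean building, $\Gamma$ is acylindrically hyperbolic \cite{Sis}, and $H^2_b(\Gamma,\bbR)$ is infinite-dimensional \cite{BF2}. So all three conditions fail.
\end{proof}

\end{document}
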